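# Optimistic regret minimization for extensive-form games at a rate polylogarithmic in the game size

Claude

*Autonomous unpublished manuscript*

## Abstract

Farina, Kroer and Sandholm showed that optimistic regret minimization with dilated regularizers solves zero-sum extensive-form games at rate $O(1/T)$. The best known constant in this rate is the logarithm of the number of pure strategies. It can be linear in the size $N$ of the game tree, and it is optimal in the standard framework, where each player has a separate regularizer.

We use one regularizer shared by both players. For games with $k$ stages of play and arbitrary imperfect information, we obtain the rate $O_k(\log^{2k-1}N)/T$ with closed-form, linear-time iterations. We also show that a factor $\log^{k-2}N$ is unavoidable for regularizers of this kind. As a consequence of the rate, refereed games with any constant number of rounds can be decided in PSPACE.

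## 1. Setting and previous results

Consider a two-player zero-sum game with perfect recall, played on a tree with $N$ nodes. At a leaf $h$, player 1 pays $u(h)\in[-1,1]$.

Let $\mathcal X,\mathcal Y$ be the sequence-form strategy polytopes. For a node $h$, let $c(h)>0$, $x(h)$ and $y(h)$ be the products of the probabilities with which chance, player 1 and player 2 take the actions leading to $h$. Thus $x(h)$ is a coordinate of $x\in\mathcal X$. Put
$$P_{x,y}(h)=c(h)x(h)y(h),\qquad U(x,y)=\sum_{h\text{ leaf}}P_{x,y}(h)u(h),$$
$$\operatorname{gap}(x,y)=\max_{y'}U(x,y')-\min_{x'}U(x',y).$$
For the average of $T$ iterates, $T\cdot\operatorname{gap}$ is the sum of the players' regrets. We write $D_f(z'\|z)$ for the Bregman divergence of $f$.

**General games.** Farina, Kroer and Sandholm [1] proved an explicit strong-convexity bound for the dilated Euclidean regularizer of [2]. They deduced $\operatorname{gap}\le C/T$ for optimistic follow-the-regularized-leader (OFTRL), with $C$ polynomial in $N$ and exponential in the depth. The exponential dependence was removed in [3].

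The best known constant is
$$C=O(\ln|\mathcal V_1|+\ln|\mathcal V_2|),\tag{1}$$
where $\mathcal V_i$ is player $i$'s set of reduced pure strategies. It is attained by kernelized multiplicative weights, or equivalently by weight-one dilated entropy [4, 5, 6]. Separate step sizes replace the sum by a geometric mean. Both logarithms can be $\Theta(N)$, even if each player moves only once.

Soleymani et al. [7], sharpening [6], proved that the scale $\ln|\mathcal V_i|$ is optimal for single-player regularizers on every sequence-form polytope.

For matrix games, $\tilde O(\varepsilon^{-2/3})$ matrix-vector products suffice to reach gap $\varepsilon$ [8]. This is better in $\varepsilon$, but on the normal form of an extensive-form game its hidden factors are powers of $\ln|\mathcal V_i|$.

**Two-stage games.** Polylogarithmic dependence on $N$ is known when one player finishes moving before the other starts. Sherman [9] obtained the rate $O(\log N)/T$ for box-simplex games; see also [10]. Gutoski and Wu [11] gave a parallel algorithm for two-stage interactions that runs in time $\operatorname{poly}(\log N,1/\varepsilon)$. To my knowledge, no such bound was known for three or more stages.

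## 2. New results

A *cut* is a set of nodes that meets every root-to-leaf path exactly once. On any cut, $P_{x,y}$ is a probability distribution.

Let $C_0=\{\text{root}\},C_1,\dots,C_k=\{\text{leaves}\}$ be cuts, each weakly below the previous one. *Stage $d$* consists of the nodes weakly below $C_{d-1}$ and strictly above $C_d$. The game *has $k$ stages* if these cuts can be chosen so that, in each stage, all non-chance nodes belong to one player, its *owner*.

A stage may contain any number of moves and chance events, and information sets may cross stages. If the moving player changes at most $s$ times on every play, the game has $s+2$ stages: alternate the owners and extend each stage as far as possible.

For $g$ below $h$, write $c(g|h)=c(g)/c(h)$. Fix numbers
$$L_d\ \ge\ 1+\ln\max_{h\in C_{d-1}}\ \sum_{g\in C_d,\ g\succeq h}c(g|h).$$
One can always take $L_d=1+\ln N$. If the owner makes at most $m$ moves in the stage, each with at most $n$ actions, one can take $L_d=1+m\ln n$. Indeed, under uniform play $g$ is reached from $h$ with probability at least $c(g|h)n^{-m}$.

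Set $\lambda_k=1$ and $\lambda_{d-1}=(50L_d)^2\lambda_d$ for $2\le d\le k$. Define
$$\Gamma=\lambda_1L_1=L_1\prod_{d=2}^k(50L_d)^2,$$
$$R(x,y)=\sum_{d=1}^k\lambda_d f_d(x,y),\qquad f_d(x,y)=\sum_{h\in C_d}P_{x,y}(h)\ln\big(x(h)y(h)\big).$$

**Algorithm.** Let $\eta=1/50$, and let $x_0,y_0$ be the uniform strategies. For $t\ge0$, let $x_{t+1}$ and $y_{t+1}$ minimize, respectively,
$$\begin{aligned}
F_t(x)&=\eta\Big(\sum_{s=1}^tU(x,y_s)+U(x,y_t)\Big)+R(x,y_t),\\
G_t(y)&=-\eta\Big(\sum_{s=1}^tU(x_s,y)+U(x_t,y)\Big)+R(x_t,y).
\end{aligned}\tag{2}$$
Output the averages $\bar x_T,\bar y_T$ of iterates $1,\dots,T$. This is the OFTRL algorithm of [1], except that each player's regularizer depends on the opponent's last strategy.

**Theorem 1.** In every $k$-stage game the following hold.

(a) We have $-1.001\,\Gamma\le R\le0$. For all fully mixed profiles $z,z'$,
$$D_R(z'\|z)\ge\frac13\sum_{h\text{ leaf}}\Big(\sqrt{P_{z'}(h)}-\sqrt{P_z(h)}\Big)^2 .$$

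(b) Each iteration of (2) takes $O(N)$ arithmetic operations, counting $\exp$ and $\ln$ as operations. For every $T\ge1$,
$$\operatorname{gap}(\bar x_T,\bar y_T)\le\frac{210\,\Gamma}{T}.$$

(c) If the iterates are fully mixed but minimize (2) only up to an additive error $\delta\le1$, the bound increases by at most $400\sqrt{\Gamma\delta}$.

For fixed $k$, an $\varepsilon$-equilibrium therefore costs $O(N\log^{2k-1}N/\varepsilon)$ operations. For $k=o(\log N/\log\log N)$, it costs $N^{1+o(1)}/\varepsilon$.

**Example.** The players alternate for $k$ moves, with $n$ actions per move. After each move, the other player receives one of $m$ noisy signals, all of positive probability. The player making move $d$ has $\ln|\mathcal V|\ge m^{\lfloor d/2\rfloor}\ln n$. So even the geometric-mean form of (1) is at least $m^{(k-1)/2}\ln n$. In contrast, $\Gamma=O_k(\log^{2k-1}n)$ does not depend on $m$.

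For very deep games, $\Gamma$ can exceed (1). The next theorem interpolates between the two bounds. Let $\mathcal V_i^j$ be player $i$'s set of reduced pure strategies on the information sets that meet stages $1,\dots,j$.

**Theorem 2.** For each $1\le j\le k$, there is a regularizer with which (2) has linear-time iterations and
$$\operatorname{gap}(\bar x_T,\bar y_T)\le\frac{210}{T}\big(1+\ln|\mathcal V_1^j|+\ln|\mathcal V_2^j|\big)\prod_{d>j}(50L_d)^2 .$$
The case $j=k$ is (1).

To state a lower bound, define for a rectangle $\{x,x'\}\times\{y,y'\}$
$$\square f=f(x',y')-f(x',y)-f(x,y')+f(x,y).$$
Call a convex function $\Psi$ on $\mathcal X\times\mathcal Y$ *admissible* if, on every rectangle, its mean over the four corners exceeds its value at the centre by at least $|\square U|$. Up to a constant factor, this includes Sherman's area-convex functions [9]. It also includes the sums of strongly convex regularizers used in [1, 3, 6], scaled by the operator norm of the payoff matrix.

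**Theorem 3.** The function $16R$ is admissible. Conversely, for all integers $k\ge2$ and $b\ge1$, there is a $k$-stage game with $N\le8\cdot4^{b(k-2)}$ in which every admissible function has range at least $4(b/2)^{k-2}$.

Thus the worst-case optimal range lies between $\Omega_k(\log^{k-2}N)$ and $O_k(\log^{2k-1}N)$.

Finally, let $\mathrm{RG}(r)$ be the class of languages decided by a polynomial-time private-coin referee who exchanges $r$ private messages, in parallel, with each of two competing provers. Feige and Kilian [12] proved $\mathrm{RG}(2)=\mathrm{PSPACE}$ and $\mathrm{RG}(\mathrm{poly})=\mathrm{EXP}$. The case of constant $r>2$ is stated as open in [11], and I know of no later resolution.

**Theorem 4.** $\mathrm{RG}(r)=\mathrm{PSPACE}$ for every constant $r\ge2$.

**Scope.** Algorithm (2) is a self-play method that reads the opponent's strategy. It bounds the sum of the regrets, so it does not conflict with the adversarial lower bound of [7]. Theorem 3 concerns regularizers, not arbitrary algorithms. The numerical constants are not optimized.

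**Ideas from earlier work.** Coupling the players through one regularizer is Sherman's idea [9]. Liu, Farina and Ozdaglar [13] introduced reach-weighted "bidilated" regularizers, with depth-dependent learning rates. They perturb the game by the difference of the two players' terms, whereas $R$ is a weighted sum of those terms. The cut-and-paste and Pythagorean properties of Hellinger distance are from [14]. The treatment of the payoff terms follows [15, 16]. The recursion in Theorem 3 is modelled on an argument of Qiu [17].

## 3. The regularizer and one iteration

Strategies in Sections 3–6 are fully mixed unless they are best responses. Range bounds extend to all strategies by continuity.

Suppose player 1 owns stage $d$, and let $h\in C_{d-1}$. Sums over $g$ run over the descendants of $h$ in $C_d$. For such $g$ we have $y(g)=y(h)$. With $x(g|h)=x(g)/x(h)$, the numbers $p_h^x(g)=c(g|h)x(g|h)$ form a probability distribution. Put
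$$H_h(x)=\sum_gp_h^x(g)\ln\frac1{x(g|h)},\qquad E_d(x,y)=\sum_{h\in C_{d-1}}P_{x,y}(h)H_h(x).$$
Define $E_d$ symmetrically when player 2 owns the stage.

The mean of $1/x(g|h)$ under $p_h^x$ is $\sum_gc(g|h)$. Apply Jensen's inequality to $\ln$, and to $\ln^2$, which is concave on $[e,\infty)$. This gives
$$0\le H_h(x)\le L_d-1,\qquad \sum_gp^x_h(g)\ln^2\frac e{x(g|h)}\le L_d^2.\tag{3}$$

With $f_0=0$, we have $f_d-f_{d-1}=-E_d$. Set $w_d=\sum_{i\ge d}\lambda_i$. Then
$$R=-\sum_dw_dE_d=\sum_{h\text{ player node}}w_{d(h)}P_{x,y}(h)\sum_a\pi(a|h)\ln\pi(a|h).\tag{4}$$
Here $d(h)$ is the stage of $h$, and $\pi$ is the behaviour strategy of the player moving at $h$.

Since $L_d\ge1$, we have $w_d\le\frac{2500}{2499}\lambda_d$, and $\lambda_dL_d\le\lambda_{d-1}/2500$ for $d\ge2$. Consequently, for every $j$ and every $K\ge1$,
$$w_jK+\sum_{d>j}w_dL_d\le1.001\,\lambda_jK.\tag{5}$$
By (3)–(5),
$$-\Omega\le R\le0,\qquad\text{where }\ \Omega:=\sum_dw_d(L_d-1)\le1.001\,\Gamma .$$

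**Computing an iteration.** Let $p_I$ be the parent sequence of an information set $I$ of player 1. By (4),
$$F_t(x)=\langle\ell,x\rangle+\sum_I\tau_I\sum_ax(Ia)\ln\frac{x(Ia)}{x(p_I)},\qquad \tau_I=\sum_{h\in I}w_{d(h)}c(h)y_t(h)>0.$$
The vector $\ell$ collects the payoff terms and the terms of (4) at player 2's nodes. One pass over the tree updates $\ell$ and $\tau$. As in [2], compute from the bottom up
$$\begin{aligned}
Q(Ia)&=\ell(Ia)+\sum_{I':\,p_{I'}=Ia}v(I'),\\
v(I)&=-\tau_I\ln\sum_ae^{-Q(Ia)/\tau_I},\\
\pi^*(a|I)&=e^{(v(I)-Q(Ia))/\tau_I}.
\end{aligned}\tag{6}$$
Substituting $\tau_I\ln\pi^*(a|I)=v(I)-Q(Ia)$ and telescoping gives
$$F_t(x)=\text{const}+\sum_I\tau_I\,x(p_I)\,\mathrm{KL}\big(\pi(\cdot|I)\,\|\,\pi^*(\cdot|I)\big).$$
So $\pi^*$ is the minimizer. It is fully mixed and costs $O(N)$ operations. The same holds for $G_t$.

## 4. The geometry of rectangles

Fix a rectangle $\{x,x'\}\times\{y,y'\}$. Each corner $z$ gives a unit vector $\sqrt{P_z}\in\mathbb R^{C_d}$. The sides of the resulting quadrilateral have lengths $X_d(y),X_d(y'),Y_d(x),Y_d(x')$, where
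$$X_d(y)^2=\sum_{C_d}c\,y\,(\sqrt x-\sqrt{x'})^2,\qquad Y_d(x)^2=\sum_{C_d}c\,x\,(\sqrt y-\sqrt{y'})^2 .$$
Node arguments are suppressed in these sums. Both diagonals have the same length $\rho_d$, given by
$$\rho_d^2=2-2\sum_{C_d}c\sqrt{xx'yy'}.$$
Note that $\rho_0=0$. Since $y+y'\ge2\sqrt{yy'}$,
$$X_d(y)^2+X_d(y')^2=4-2\sum_{C_d}c\,(y+y')\sqrt{xx'}\le2\rho_d^2.\tag{7}$$
The same inequality holds for $Y_d$.

When player 1 owns stage $d$, define for $h\in C_{d-1}$
$$s_h^2=\sum_gc(g|h)\big(\sqrt{x(g)}-\sqrt{x'(g)}\big)^2.$$
Then
$$X_d(y)^2=\sum_{h\in C_{d-1}}c(h)y(h)s_h^2,\qquad s_h^2\le x(h)+x'(h).\tag{8}$$

The next two lemmas show that the interaction between the players in stage $d$ carries a factor $\rho_{d-1}$. The much larger weight $\lambda_{d-1}$ will absorb it.

**Lemma 5.** $|X_d(y)-X_d(y')|\le\sqrt2\,\rho_{d-1}$, and likewise for $Y_d$.

*Proof.* If player 2 owns stage $d$, summing over descendants gives $X_d=X_{d-1}$. By (7), both sides then have length in $[0,\sqrt2\rho_{d-1}]$.

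If player 1 owns the stage, the reverse triangle inequality, (8) and (7) give
$$|X_d(y)-X_d(y')|^2\le\sum_{C_{d-1}}c\,(\sqrt y-\sqrt{y'})^2s_h^2\le Y_{d-1}(x)^2+Y_{d-1}(x')^2\le2\rho_{d-1}^2.\qquad∎$$

**Lemma 6.** $|\square E_d|\le4\sqrt2\,L_d\,\rho_{d-1}\rho_d$.

*Proof.* By symmetry, assume player 1 owns the stage. Let $\phi(t)=t\ln(1/t)$. For $0<s\le t\le1$,
$$\phi(t)-\phi(s)=(t-s)\ln(1/t)-s\ln(t/s),\qquad 0\le s\ln(t/s)\le t-s.$$
Hence
$$|\phi(t)-\phi(s)|\le(t-s)\ln\frac et\le|\sqrt t-\sqrt s|\Big(\sqrt t\ln\frac et+\sqrt s\ln\frac es\Big).\tag{9}$$

Fix $h\in C_{d-1}$. Write $H=H_h(x)$, $H'=H_h(x')$ and $\mu=\big\|\sqrt{p_h^x}-\sqrt{p_h^{x'}}\big\|_2$. Apply (9) to $x(g|h)$ and $x'(g|h)$, and sum with weights $c(g|h)$. Cauchy–Schwarz and (3) give
$$|H'-H|\le2L_d\,\mu .$$

Let $a=\sqrt{x(h)}$ and $a'=\sqrt{x'(h)}$. Direct expansion gives the two identities
$$s_h^2=(a'-a)^2+aa'\mu^2,$$
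$$a'^2H'-a^2H=(a'-a)(a'H'+aH)+aa'(H'-H).$$
Using $2aa'\le(a+a')\sqrt{aa'}$, we obtain
$$|a'^2H'-a^2H|\le L_d(a+a')\big(|a'-a|+\sqrt{aa'}\,\mu\big)\le\sqrt2\,L_d(a+a')s_h.$$

Now $\square E_d=\sum_{C_{d-1}}c\,(y'-y)(x'H'-xH)$. Therefore
$$|\square E_d|\le\sqrt2L_d\sum_{C_{d-1}}c\,\Big[(\sqrt x+\sqrt{x'})\,|\sqrt{y'}-\sqrt y|\Big]\Big[(\sqrt y+\sqrt{y'})\,s_h\Big].$$
The $c$-weighted sum of squares of the first bracket is at most $2Y_{d-1}(x)^2+2Y_{d-1}(x')^2\le4\rho_{d-1}^2$. By (8), that of the second is at most $2X_d(y)^2+2X_d(y')^2\le4\rho_d^2$. Cauchy–Schwarz finishes the proof. ∎

Define weighted sides and a weighted diagonal by
$$X(x,x';y)^2=\sum_{d=1}^k\lambda_dX_d(y)^2,\quad Y(y,y';x)^2=\sum_{d=1}^k\lambda_dY_d(x)^2,\quad\rho^2=\sum_{d=1}^k\lambda_d\rho_d^2.$$
We write $X(y)$ and $Y(x)$ when the rectangle is clear. Put $\Delta=\sqrt{2w_1}$ and $\theta=\sqrt2/50$.

**Lemma 7.** The following hold, as do the symmetric statements for $Y$.

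- **(P1)** $X(\cdot,\cdot;y)$ is a pseudometric bounded by $\Delta$, and $D_{R(\cdot,y)}(x'\|x)\ge X(x,x';y)^2$.
- **(P2)** $\rho$ is at most the sum of any two adjacent sides.
- **(P3)** $|X(y)-X(y')|\le\theta\rho$.
- **(P4)** $|\square U|\le2\rho^2$.
- **(P5)** $|\square R|\le0.12\,\rho^2$.

*Proof.* (P1) Each $X_d$ is a Euclidean distance between nonnegative unit vectors, which gives the first claim. Up to a linear function, $f_d(\cdot,y)$ equals $\sum_{C_d}c\,y\,x\ln x$. Its Bregman divergence is therefore
$$\sum_{C_d}c\,y\,\big(x'\ln(x'/x)-x'+x\big).$$
This is at least $X_d(y)^2$, because $\ln(x'/x)\ge2(1-\sqrt{x/x'})$.

(P2) This is the triangle inequality.

(P3) By Lemma 5, $|X(y)-X(y')|^2\le2\sum_{d\ge2}\lambda_d\rho_{d-1}^2\le2\rho^2/2500$.

(P4) At each leaf,
$$(x'-x)(y'-y)=(\sqrt{x'y'}-\sqrt{xy})^2-(\sqrt{x'y}-\sqrt{xy'})^2.$$
Hence $|\square U|\le2\rho_k^2\le2\rho^2$.

(P5) For $d\ge2$ we have $\lambda_dL_d=\sqrt{\lambda_{d-1}\lambda_d}/50$. Lemma 6 and Cauchy–Schwarz give
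$$|\square R|\le\frac{1.001\cdot4\sqrt2}{50}\sum_{d\ge2}\sqrt{\lambda_{d-1}}\,\rho_{d-1}\sqrt{\lambda_d}\,\rho_d\le0.12\,\rho^2.\qquad∎$$

**Proof of Theorem 1(a).** The range was bounded in Section 3. For $z=(x,y)$ and $z'=(x',y')$, properties (P1), (P2) and (P5) give
$$D_R(z'\|z)=D_{R(\cdot,y)}(x'\|x)+D_{R(x,\cdot)}(y'\|y)+\square R\ge\tfrac12\rho^2-0.12\rho^2\ge\tfrac13\rho_k^2.\qquad∎$$

## 5. Proof of Theorem 1(b) and (c)

We use only (P1)–(P5), the bound $-\Omega\le R\le0$, and the fact that exact minimizers are fully mixed. Part (b) is the case $\delta=0$.

The points $x_{T+1},y_{T+1}$ occur only in the analysis, so take them to be exact minimizers. Set $x_{-1}=x_0$ and $y_{-1}=y_0$.

Write $f_{i,j}=f(x_i,y_j)$. Let $\square_{i,j}$ and $\rho_{i,j}$ refer to the rectangle $\{x_i,x_{i+1}\}\times\{y_j,y_{j+1}\}$. For $0\le t\le T$, define
$$\alpha_t=X(x_t,x_{t+1};y_{t-1}),\qquad\beta_t=Y(y_t,y_{t+1};x_{t-1}),$$
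$$q_t=\rho_{t,t},\qquad r_t=\rho_{t,t-1},\qquad r'_t=\rho_{t-1,t}.$$
Set all five to zero at $t=-1$. Norms below are Euclidean norms over $0\le t\le T$.

**Step 1: the diagonals are controlled by $\alpha$ and $\beta$.** By (P3),
$$X(x_t,x_{t+1};y_t)\le\alpha_t+\theta r_t,\qquad Y(y_t,y_{t+1};x_t)\le\beta_t+\theta r'_t.$$
One more application of (P3) gives
$$Y(y_{t-1},y_t;x_t)\le\beta_{t-1}+\theta r'_{t-1}+\theta q_{t-1},$$
and symmetrically for $X$. So (P2) yields
$$\begin{aligned}
q_t&\le\alpha_t+\beta_t+\theta(r_t+r'_t),\\
r_t&\le\alpha_t+\beta_{t-1}+\theta(r'_{t-1}+q_{t-1}),\\
r'_t&\le\beta_t+\alpha_{t-1}+\theta(r_{t-1}+q_{t-1}).
\end{aligned}$$
Let $M=\max(\|q\|,\|r\|,\|r'\|)$. Taking norms gives $(1-2\theta)M\le\|\alpha\|+\|\beta\|$. Since $(1-2\theta)^2>0.88$,
$$0.44\,M^2\le\|\alpha\|^2+\|\beta\|^2.\tag{10}$$

**Step 2: one step of the potential.** Let $\Phi_t=F_t(x_{t+1})+G_t(y_{t+1})$. Fix $t\ge1$, and let $x^*$ be the exact minimizer of $F_{t-1}$. By (P1),
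$$F_{t-1}(x)-F_{t-1}(x^*)\ge X(x,x^*;y_{t-1})^2.$$
In particular, $X(x_t,x^*;y_{t-1})\le\sqrt\delta$. With $\xi=2\Delta\sqrt\delta+\delta$, it follows that
$$F_{t-1}(x_{t+1})-F_{t-1}(x_t)\ge(\alpha_t-\sqrt\delta)_+^2-\delta\ge\alpha_t^2-\xi .$$
The same argument applies to $G_{t-1}$. Adding $(F_t-F_{t-1})(x_{t+1})$ and $(G_t-G_{t-1})(y_{t+1})$ gives
$$\Phi_t-\Phi_{t-1}\ge\alpha_t^2+\beta_t^2-2\xi+\eta A_t+B_t,$$
where
$$\begin{aligned}
A_t&=2U_{t+1,t}-U_{t+1,t-1}-2U_{t,t+1}+U_{t-1,t+1},\\
B_t&=R_{t+1,t}-R_{t+1,t-1}+R_{t,t+1}-R_{t-1,t+1}.
\end{aligned}$$
Let $J_t=U_{t+1,t}-U_{t,t+1}$. Expanding the rectangles verifies
$$\begin{aligned}
A_t&=J_t-J_{t-1}+\square_{t,t-1}U-\square_{t-1,t}U,\\
B_t&=R_{t,t}-R_{t-1,t-1}+\square_{t,t-1}R+\square_{t-1,t}R+\square_{t-1,t-1}R.
\end{aligned}$$
The second identity is where sharing $R$ matters: the changes in the two players' regularizers telescope, up to rectangle terms.

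**Step 3: summation.** Sum over $1\le t\le T$. By (P4) and (P5), the rectangle terms have total absolute value at most
$$0.16\big(\|r\|^2+\|r'\|^2\big)+0.12\|q\|^2\le0.44M^2.$$
Use (10), together with $\alpha_0^2+\beta_0^2\le2\Delta^2$ and $|J_t|\le2$, to get
$$\Phi_T-\Phi_0\ge-2\Delta^2-2T\xi-4\eta-\Omega.$$

We have $\Phi_0\ge-2\eta-2\Omega$. Evaluating $F_T$ and $G_T$ at best responses to $\bar y_T$ and $\bar x_T$, and using $R\le0$, gives
$$\Phi_T\le-\eta T\operatorname{gap}(\bar x_T,\bar y_T)+2\eta.$$
Combining these three inequalities,
$$\operatorname{gap}(\bar x_T,\bar y_T)\le\frac{8+150\,\Omega+100\Delta^2}{T}+100\,\xi.\tag{11}$$
By (5), $150\Omega+100\Delta^2\le200\sum_dw_dL_d\le201\Gamma$. Finally, $\Gamma\ge1$ and $\xi\le4\sqrt{\Gamma\delta}$. This proves (b) and (c). ∎

## 6. Proof of Theorem 2

Let $\mathcal J$ be the set of player 1's information sets that meet stages $1,\dots,j$. By perfect recall, $\mathcal J$ is closed under predecessors. Define
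$$\varphi_1(x)=\sum_{I\in\mathcal J}\sum_ax(Ia)\ln\frac{x(Ia)}{x(p_I)},$$
and define $\varphi_2$ likewise.

Recursion (6) with $\tau=1$ and $\ell=0$ reads $e^{-v(I)}=\sum_a\prod_{I':p_{I'}=Ia}e^{-v(I')}$. This counts reduced pure strategies, so $-\ln|\mathcal V_i^j|\le\varphi_i\le0$.

Put $\varphi=\varphi_1+\varphi_2$ and $w_{k+1}=0$, and use the regularizer
$$R^j=w_j\varphi-\sum_{d>j}w_dE_d=\lambda_j\varphi+w_{j+1}(\varphi-f_j)+\sum_{d>j}\lambda_df_d.$$
Its iterations are again given by (6), with all $\tau_I>0$.

The divergence of $\varphi_1$ is
$$\sum_{I\in\mathcal J}x'(p_I)\,\mathrm{KL}\big(\pi'(\cdot|I)\,\|\,\pi(\cdot|I)\big).$$
The divergence of $f_j(\cdot,\tilde y)$ is the same sum, with the term for $I$ multiplied by a weight at most $\sum_{h\in I}c(h)\tilde y(h)$. This last quantity is the probability of reaching $I$ when player 1 plays towards it, so it is at most 1. Hence, as in [6], for every $\tilde y$,
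$$D_{\varphi_1}(x'\|x)\ge D_{f_j(\cdot,\tilde y)}(x'\|x)\ge X_j(\tilde y)^2.$$

Redefine
$$X(x,x';y)^2=\lambda_j\sup_{\tilde y}X_j(\tilde y)^2+\sum_{d>j}\lambda_dX_d(y)^2,\qquad\rho^2=\sum_{d\ge j}\lambda_d\rho_d^2,$$
and redefine $Y$ symmetrically. The five properties still hold:

- (P1) follows from the divergence comparison and the second formula for $R^j$, with $\Delta^2=2w_j$.
- (P2) and (P4) follow as before.
- (P3) follows from Lemma 5 for $d>j$, since the level-$j$ term does not depend on $y$.
- (P5) follows from Lemma 6 for $d>j$, since $\square\varphi=0$.

Let $K=1+\ln|\mathcal V_1^j|+\ln|\mathcal V_2^j|$. Then (11) holds with $\Omega=w_j(K-1)+\sum_{d>j}w_dL_d$. By (5), its numerator is at most $210\lambda_jK$. ∎

## 7. Proof of Theorem 3

**Admissibility.** By continuity, it suffices to consider fully mixed strategies. Theorem 1(a) shows that $R$ is convex. Let $(\hat x,\hat y)$ be the centre of a rectangle. By (P1),
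$$\frac{R(x,y)+R(x',y)}2-R(\hat x,y)\ge\frac{X(x,\hat x;y)^2+X(x',\hat x;y)^2}2\ge\frac{X(y)^2}4.$$
Apply this at $y$ and at $y'$, and then apply its analogue for player 2 at $\hat x$. The quantity $Y(x)^2$ is linear in $x$. So the corner mean of $R$ exceeds its central value by at least
$$\tfrac18\big(X(y)^2+X(y')^2+Y(x)^2+Y(x')^2\big)\ge\tfrac18\rho^2\ge\tfrac1{16}|\square U|,$$
by (P2) and (P4).

**The hard games.** Let $\mathcal G_0$ be matching pennies with payoffs $\pm1$. It has two stages. The game $\mathcal G_r$ proceeds as follows:

1. One player publicly chooses $s\in\{0,1\}^b$.
2. The other publicly chooses $m\in\{0,\dots,b\}$.
3. They play a copy of $\mathcal G_{r-1}$.

Assign the roles so that the player choosing $m$ moves first in $\mathcal G_{r-1}$. Then $\mathcal G_r$ has $r+2$ stages and at most $8\cdot4^{br}$ nodes.

We construct a finitely supported random profile $Z_r$ of $\mathcal G_r$ such that every admissible $\Psi$ satisfies
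$$\mathbb E\,\Psi(Z_r)-\Psi(\mathbb EZ_r)\ge4(b/2)^r.\tag{12}$$
Taking $r=k-2$ then proves the theorem.

Let $Z_0$ be a uniformly random pure profile. The rectangle of pure profiles has $|\square U|=4$, so (12) holds for $r=0$.

For $r\ge1$, draw $S$ uniformly from $\{0,1\}^b$. Independently, draw independent copies $Z^{s,m}$ of $Z_{r-1}$. In the profile $Z_r$, the first mover chooses $S$. The other player answers $s$ with the length $m(s)$ of the longest common prefix of $s$ and $S$. In subgame $(s,m)$ they play $Z^{s,m}$.

Reveal this randomness in the following order. For $m=0,\dots,b-1$, reveal the profiles $Z^{s,m}$ one at a time, and then reveal bit $m+1$ of $S$. Finally reveal everything else. The conditional expectations of $Z_r$ form a martingale in $\mathcal X\times\mathcal Y$. By convexity, no step decreases the expectation of $\Psi$.

Consider the step revealing $Z^{s,m}$, where $m<b$ and $s$ agrees with the $m$ revealed bits of $S$. At this time the action $s$ has conditional probability $2^{m-b}$, and the answer $m$ to $s$ has conditional probability $1/2$.

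This step changes only the coordinates inside subgame $(s,m)$. They equal the subgame's own sequence-form coordinates, multiplied by $2^{m-b}$ for the first mover and by $1/2$ for the other player. On this affine copy of the subgame's strategy space, $U$ equals a constant plus $2^{m-b-1}$ times the subgame payoff.

The restriction of $\Psi$ to this copy, divided by $2^{m-b-1}$, is therefore admissible for $\mathcal G_{r-1}$. By induction, the step increases the conditional expectation of $\Psi$ by at least $2^{m-b-1}\cdot4(b/2)^{r-1}$.

For each of the $b$ values of $m$ there are $2^{b-m}$ such strings $s$. Summing gives (12). ∎

## 8. Proof of Theorem 4

We have $\mathrm{PSPACE}=\mathrm{RG}(2)\subseteq\mathrm{RG}(r)$ by [12]. For the converse we prove a stronger statement.

Allow polynomially many messages, on a fixed schedule that splits into $k=O(1)$ phases, with only one prover sending messages in each phase. A simultaneous answer by both provers counts as two phases. Allow any polynomial-time computable completeness and soundness thresholds that differ by at least $1/\mathrm{poly}$. Here "poly" means polynomial in the input length. We show that the language is in PSPACE.

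**The game.** Pad all messages to a fixed length. Chance first chooses all the referee's coins, and the provers' messages are the moves. An information set consists of the nodes at which the moving prover has the same view. The payoff is $\pm1$ according to the verdict.

This is a $k$-stage perfect-recall game with polynomial depth and $N=2^{\mathrm{poly}}$. Nodes and information sets have names of polynomial length and can be enumerated in polynomial space.

Take $L_d=\lceil1+\ln N\rceil$, so that $\Gamma=\mathrm{poly}$. By Theorem 1(c), some $T=\mathrm{poly}$ and $\delta=1/\mathrm{poly}$ make $U(\bar x_T,\bar y_T)$ close enough to the game value to decide the input.

**Rounding.** Store each iterate as a table of dyadic behaviour probabilities. Let $\gamma=2^{-B}$, and at each information set proceed as follows:

1. Approximate each $\pi^*(a|I)$ in (6) from below, within $2\gamma$, by a nonnegative multiple of $\gamma$.
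2. Give the missing mass to the first action.
3. Mix in the uniform distribution with weight $\gamma$.

The resulting probabilities are at least $\gamma/N$, and they differ from $\pi^*$ by at most $\zeta=O(N\gamma)$.

Such a perturbation changes each $x(h)$ by at most $N\zeta$. By the first inequality in (9), it changes each term $\pi\ln\pi$ by at most $2\sqrt\zeta$. By (4), it therefore changes the objective by at most $(NT\Gamma)^{O(1)}\sqrt\zeta$. Thus some $B=\mathrm{poly}$ gives error at most $\delta$.

**Working precision.** The stored probabilities are at least $2^{-\mathrm{poly}}$ and the depth is polynomial. Hence every $\tau_I$ is at least $2^{-\mathrm{poly}}$. The quantities $\tau,\ell,Q,v$ are at most $2^{\mathrm{poly}}$ in absolute value.

Evaluate (6) after subtracting $\min_aQ(Ia)$, so that the argument of the logarithm lies in $[1,N]$. Each level of the recursion then amplifies absolute errors by a factor of at most $2^{\mathrm{poly}}$. There are polynomially many levels, so polynomially many bits suffice for one iteration. The required precision does not grow from one iteration to the next, because $F_t$ and $G_t$ are defined by the stored iterates.

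**Space.** The whole computation is a sequence of polynomially many tables: a bounded number for each level of the tree in each iteration. Each table has exponentially many entries of polynomial length.

Each entry can be computed in polynomial space, given access to the entries of earlier tables. It requires only sums and minima over enumerable sets, products of polynomially many numbers, and division, $\exp$ and $\ln$ to polynomial precision.

Instead of storing the tables, recompute each entry whenever it is needed. The recursion has polynomial depth and uses polynomial space per level. Hence $U(\bar x_T,\bar y_T)$ can be approximated to the required accuracy in polynomial space. ∎
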